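\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}

\begin{document}

\title{Fractional matchings in uniform hypergraphs\\ and the optimal storage allocation problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For all sufficiently large $n$ and all positive integers $k$ and $T$, we determine exactly the maximum number of edges in an $n$-vertex $k$-uniform hypergraph with fractional matching number at most $T$. The lower bound on $n$ is an absolute constant, so $k$ and $T$ may grow with $n$ in any way. For large $n$, this answers a question of Alon, Frankl, Huang, R\"odl, Ruci\'nski and Sudakov on distributed storage, and confirms the conjecture of Kikuta and Ruckle for integer budgets. The main tool is a new small deviation inequality for Bernoulli sums with coefficients of both signs.
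\end{abstract}

\section{Introduction}

A \emph{$k$-graph} on $[n]=\{1,\dots,n\}$ is a family $H$ of $k$-element subsets of $[n]$, called edges. We write $\nu(H)$ for the maximum number of pairwise disjoint edges and $\nu^*(H)\ge\nu(H)$ for the fractional matching number. Given nonnegative weights $w_1,\dots,w_n$, put $w(A)=\sum_{e\in A}w_e$. We say that $A$ \emph{succeeds} if $w(A)\ge1$ and \emph{fails} otherwise. By linear programming duality, $\nu^*(H)$ is the least total weight for which all edges of $H$ succeed.

\begin{defin}
Let $F^T(k,n)$ be the maximum number of edges in a $k$-graph $H$ on $[n]$ with $\nu^*(H)\le T$. Equivalently, it is the maximum number of successful $k$-sets over all weights with total at most $T$.
\end{defin}

This parameter describes a basic problem in distributed storage \cite{LDH}. A coded file of unit size is spread over $n$ nodes, with $w_e$ units at node $e$ and total budget $T$. A user who reads a random set $A$ of $k$ nodes recovers the file when $w(A)\ge1$. Alon, Frankl, Huang, R\"odl, Ruci\'nski and Sudakov \cite[Question 5.1]{AFHRRS} asked for $F^T(k,n)$ and for an optimal allocation, taking $T$ to be an integer. The same problem arises in the theory of search games. There Kikuta and Ruckle \cite{KR} conjectured that some optimal allocation always has all its nonzero weights equal (see also \cite{Cs}).

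If $n\le kT$, then all $k$-sets can be made to succeed. For $n\ge kT$ there are two natural allocations. The \emph{cover} puts weight $1$ on $T$ nodes, and the \emph{clique} puts weight $1/k$ on $kT$ nodes. They show that
\begin{equation}\label{lower}
F^T(k,n)\ge\max\left\{\binom nk-\binom{n-T}k,\ \binom{kT}k\right\}.
\end{equation}
The cover overtakes the clique somewhere in the range $kT\le n\le(k+1)T$.

Upper bounds have come from two sources. The first is the conjecture of Erd\H{o}s \cite{E} on the size of $k$-graphs with $\nu(H)\le T$. Erd\H{o}s showed that the cover is extremal for $n\ge n_0(k,T)$. Frankl \cite{F} proved this for $n\ge(2T+1)k-T$, and Frankl and Kupavskii \cite{FK} for $n\ge\frac53kT$ and large $T$. Cao, Liu and Zhang \cite{CLZ} reached $n\ge(k+1)T$ when $T$ is large in terms of $k$.

The second source is probabilistic. The authors of \cite{AFHRRS} connected the problem with a conjecture of Samuels, which was recently proved by Ling \cite{L}. The version for identically distributed variables, conjectured by \L uczak, Mieczkowska and \v{S}ileikis, was then settled by Chi, Sun and Wang \cite{CSW}. It shows that \eqref{lower} is asymptotically tight for \emph{fixed} $k$. They also deduced the Erd\H{o}s conjecture for $T$ large in terms of $k$.

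None of these results covers the transition when $k$ is large compared with $T$. For $k>T$ the whole transition lies in the range $n<k(T+1)$, where the Erd\H{o}s conjecture says nothing. Moreover, for bounded $T$ the user reads a constant fraction of the nodes, so the weights that are read are far from independent. Our main result treats all parameters at once and is exact.

\begin{theorem}\label{main}
There is an absolute constant $n_0$ such that for all $n\ge n_0$ and all positive integers $k,T$ with $kT\le n$,
$$F^T(k,n)=\max\left\{\binom nk-\binom{n-T}k,\ \binom{kT}k\right\}.$$
\end{theorem}

Thus, apart from finitely many triples $(n,k,T)$, it is optimal to store either $T$ whole copies or $kT$ pieces of size $1/k$.

When $k$ is large, the weight of a random $k$-set behaves like a weighted sum of independent Bernoulli variables. Nodes lighter than average receive \emph{negative} coefficients, which are bounded below because weights are nonnegative. This leads to the following inequality.

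\begin{theorem}\label{signed}
Let $0<p<1$, let $B_1,\dots,B_N$ be independent Bernoulli variables with parameter $p$, and let $S=\sum y_iB_i$, where $y_i\ge-1$ for all $i$. Then for every $\xi>0$,
$$\PP(S<\EE S+\xi)\ge\min\left\{(1-p)^{1/p},\ 1-(1-p)^{\xi/p}\right\}.$$
\end{theorem}

The second term is attained by $\xi/p$ coefficients equal to $-1$, when $\xi/p$ is an integer. The first is approached by $T$ equal large coefficients as $p$ increases to $1/T$. The idea of following the expected deficit below the threshold together with the failure probability is due to Ling \cite{L}; see also Han and Nie \cite{HN} and Milojevi\'c and Sudakov \cite{MS}. We use it in a different form, as a single inequality which is tight for both examples and is preserved whenever a summand is added.

The same inequality settles the binomial access model, raised at the end of \cite{AFHRRS}, for $p\le 1/T$. This consequence involves only nonnegative coefficients and can also be extracted from the argument in \cite{MS}.

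\begin{cor}\label{binom}
Let $T\le n$ be a positive integer and suppose that each node is read independently with probability $p\le1/T$. Then the largest probability of recovery with budget $T$ is $1-(1-p)^T$.
\end{cor}

Our results concern fractional matchings and integer budgets. They do not prove the Erd\H{o}s conjecture, nor its fractional form from \cite{AFHRRS}, which assumes only $\nu^*(H)<T+1$.

Section \ref{prob} contains the proof of Theorem \ref{signed} and its cases of equality. In Section \ref{local} we show that no allocation close to the cover or the clique can beat them. These ingredients are combined in Section \ref{proofmain} to prove Theorem \ref{main}. Corollary \ref{binom} is proved in Section \ref{appl}, and we close with some open problems.

\section{Signed Bernoulli sums and small deviations}\label{prob}

Fix $0\le p<1$ and $\eta\ge0$. Put $q=1-p$ and $\kappa=p/\ln(1/q)$, with $\kappa=1$ when $p=0$. For $0<u\le 1$ let
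$$m(u)=\frac{\ln(1/u)}{1-u},\qquad \psi(u)=(\kappa m(u)-1)_+,\qquad \vp(u)=(1-u)\psi(u),$$
where $m(1)=1$, and let $\ell(u)=-\kappa\ln(1-u)$. We need three elementary facts.
\begin{itemize}
\item[(F1)] $m(u)$ is decreasing, $um(u)$ is increasing, and $\kappa m(q)=1$.
\item[(F2)] $\vp(u)=(u-1-\kappa\ln u)_+$ is convex and nonincreasing. It is positive and strictly convex on $(0,q)$ and vanishes on $[q,1]$.
\item[(F3)] $\psi(ab)\ge\psi(a)+\psi(b)$, with strict inequality if $a,b<1$ and $ab<q$.
\end{itemize}
For (F3), note that $z\mapsto\psi(e^{-z})=(\kappa z/(1-e^{-z})-1)_+$ vanishes at $0$, is convex, and is strictly convex where it is positive.

For an integrable random variable $Z$ write
$$u=\PP(Z<0),\qquad G=\EE(-Z)_+,\qquad O=\EE Z_+ .$$
If $0<u<q$, define
$$\Lambda(Z)=uO-\vp(u)\big(G-\eta\ell(u)\big).$$
We call $Z$ \emph{good} if $u\notin(0,q)$ or $\Lambda(Z)\ge0$.

\begin{lemma}\label{step}
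Let $p>0$, $y\ge-\eta$ and $y\ne0$. Suppose that $Z_0$ and $Z_1=Z_0+y$ are good, and let $B$ be an independent Bernoulli variable with parameter $p$. Then $Z=Z_0+yB$ is good. Moreover, if $0<u<q$ and $\Lambda(Z)=0$, then one of the following holds:
\begin{itemize}
\item[(a)] $\eta=0$ and $Z_1\ge0$ almost surely;
\item[(b)] $y=-\eta$ and $Z_0\le0$ almost surely.
\end{itemize}
\end{lemma}

\begin{proof}
Assume $0<u<q$. Subscripts refer to $Z_0$ and $Z_1$, and we abbreviate $v=1-u$, $\vp=\vp(u)$, $\vp_i=\vp(u_i)$, and so on. Each of $u,G,O$ is the average of its two versions with weights $q$ and $p$. Put $d=|u_0-u_1|$.

If $d=0$, then $\Lambda(Z)=q\Lambda(Z_0)+p\Lambda(Z_1)$. The larger of $Z_0,Z_1$ has larger $O$ and smaller $G$, hence strictly larger $\Lambda$. So $\Lambda(Z)>0$.

Now let $d>0$. We use the identity
\begin{equation}\label{id}
uO=qu_0O_0+pu_1O_1+pq(u_0-u_1)(O_1-O_0).
\end{equation}
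Since $Z_i$ is good, for $0\le\omega\le\vp_i$ we have
\begin{equation}\label{hyp}
u_iO_i\ge\omega(G_i-\eta\ell_i)+(\vp_i-\omega)(G_i-\eta\ell_i)_+ .
\end{equation}
If $u_i=0$, then $G_i=\ell_i=0$ and $\vp_i=\infty$. If $u_i=1$, then $\vp_i=0$. In both cases the right side is read as $0$.

\medskip\noindent\emph{Case $y>0$.} Here $u_1<u<u_0\le u/q<1$. From $0\le G_0-G_1\le yu_0$ and $O_1-O_0\ge yv_0$, the last term of \eqref{id} is at least $K(G_0-G_1)$, where $K=pqdv_0/u_0$. Put $a=q(\vp-\vp_0)$. Since $u/u_0\ge q$, (F1) gives
\begin{equation}\label{use1}
a\le q\Big(-pd+\kappa\ln\frac{u_0}u\Big)=pqd\Big(\frac{\kappa m(u/u_0)}{u_0}-1\Big)\le K.
\end{equation}
Convexity of $\vp$ and $\vp(1)=0$ give $a\ge pqd\,\psi(u)$.

Apply \eqref{hyp} to $Z_0$ with $\omega=\vp_0=\vp-a/q$, and to $Z_1$ with $\omega=\vp+a/p$, which is less than $\vp_1$ by (F2). Substituting in \eqref{id},
\begin{align*}
\Lambda(Z)\ge{}&(K-a)(G_0-G_1)+(q\vp_0+p\vp_1-\vp)(G_1-\eta\ell_1)_+\\
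&+\eta\big[a(\ell_0-\ell_1)-\vp\cdot(q\ell_0+p\ell_1-\ell)\big].
\end{align*}
Using $a\ge pqd\,\psi(u)$, $\vp=v\psi(u)$ and $v=v_0+pd=v_1-qd$, we obtain
\begin{equation}\label{pos}
\begin{split}
\Lambda(Z)\ge{}&(K-a)(G_0-G_1)+(q\vp_0+p\vp_1-\vp)(G_1-\eta\ell_1)_+\\
&+\eta\psi(u)\,(v\ell-qv_0\ell_0-pv_1\ell_1).
\end{split}
\end{equation}
The first two terms are nonnegative. The last bracket is positive, because $v\ell=-\kappa v\ln v$ is strictly concave in $v$. Hence $\Lambda(Z)\ge0$. Equality forces $\eta=0$ and then $G_1=0$, which is (a).

\medskip\noindent\emph{Case $y<0$.} Here $u_0<u<u_1$. Put $\Delta=G_1-G_0$, so that $0\le\Delta\le|y|u_1\le\eta u_1$. Since $O_0-O_1\ge|y|v_1$, the last term of \eqref{id} is at least $K\Delta$, where now $K=pqdv_1/u_1$.

Apply \eqref{hyp} to $Z_1$ with $\omega=\vp_1$, and to $Z_0$ with $\omega=(\vp-p\vp_1)/q\in[0,\vp_0]$. As $G=G_0+p\Delta$, this gives
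$$\Lambda(Z)\ge\eta\Gamma-\Delta\big(p(\vp-\vp_1)-K\big),\qquad
\Gamma=\vp\cdot(\ell-\ell_0)-p\vp_1\cdot(\ell_1-\ell_0).$$
Write $f(z)=zm(z)$, with $f(0)=0$, and let $s=d/v_0\le1$. Then $v=v_0(1-ps)$ and $v_1=v_0(1-s)$, so by (F1)
\begin{equation}\label{use2}
\Gamma=\kappa pd\big[\psi(u)f(1-ps)-\psi(u_1)f(1-s)\big]\ge pqd\big(\psi(u)-\psi(u_1)\big).
\end{equation}
Also $\vp-\vp_1\le\kappa\ln(u_1/u)-qd$ and $u_1-u=qd$. Therefore
$$u_1\big(p(\vp-\vp_1)-K\big)\le p\Big(\kappa u_1\ln\frac{u_1}u-qd\Big)\le pqd\,\psi(u/u_1).$$
Altogether,
\begin{equation}\label{neg}
\Lambda(Z)\ge pqd\Big[\eta\big(\psi(u)-\psi(u_1)\big)-\frac{\Delta}{u_1}\,\psi(u/u_1)\Big].
\end{equation}
This is nonnegative by (F3), and it vanishes only if $u_1=1$ and $\Delta=\eta$. In that case $G_1-G_0=|y|=\eta$, which is (b).
\end{proof}

We also need the infinitesimal form of this step.

\begin{lemma}\label{inf}
Let $p=0$, $y\ge-\eta$ and $y\ne0$. Suppose that $0<u_0<1$, $\Lambda(Z_0)=0$, and $Z_1=Z_0+y$ is good. Let $B_\eps$ be an independent Bernoulli variable with parameter $\eps$. Unless (a) or (b) holds, the derivative of $\Lambda(Z_0+yB_\eps)$ at $\eps=0$ is positive.
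\end{lemma}

\begin{proof}
If $d=0$, the derivative is $\Lambda(Z_1)$, which differs from $\Lambda(Z_0)=0$ as before. Otherwise repeat the previous proof with weights $1-\eps,\eps$ in place of $q,p$, keeping $\kappa=1$. The relation between $\kappa$ and the weights was used only in \eqref{use1} and \eqref{use2}. Inequality \eqref{use2} remains true, since $f(1-\eps s)\ge1-\eps$. Inequality \eqref{use1} becomes $a\le K+O(\eps^2)$, since $m(u/u_0)=1+O(\eps)$.

Now divide \eqref{pos} and \eqref{neg} by $\eps$ and let $\eps\to0$. In \eqref{pos} the first term tends to $0$. The two Jensen gaps, divided by $\eps$, tend to positive limits by strict convexity, so the total is positive unless $\eta=0$ and $G_1=0$. In \eqref{neg} the limit is positive unless $u_1=1$ and $\Delta=\eta$.
\end{proof}

To describe limits of Bernoulli sums, for $p>0$ call
$$Z=c+\sigma X+\sum_i y_i(B_i-p)$$
a \emph{$p$-sum}. Here $X$ is standard normal, the $B_i$ are Bernoulli with parameter $p$, all are independent, $y_i\neq0$ and $\sum y_i^2<\infty$. Its \emph{jump measure} is $\Pi=p\sum\delta_{y_i}$. A \emph{$0$-sum} is defined in the same way, with the series replaced by a compensated Poisson integral whose L\'evy measure $\Pi$ satisfies $\int\min(y^2,|y|)\,d\Pi<\infty$.

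\begin{lemma}\label{good}
Every $p$-sum whose jumps are at least $-\eta$ is good.
\end{lemma}

\begin{proof}
Constants are good. By Lemma \ref{step} and induction, so is every variable $c+\sum_{i\le N}y_iB_i$ with $y_i\ge-\eta$ and $p>0$. A general $Z$ is a limit of such variables in distribution, with convergence of $G$ and $O$. Indeed, we may truncate the series and approximate the normal part by a Bernoulli sum with small positive coefficients. For $p=0$ we use the Poisson approximation, with parameters tending to $0$. If $\PP(Z=0)=0$, the inequality passes to the limit. Otherwise apply it to $Z+\eps$, where $\eps\downarrow0$ and $\PP(Z=-\eps)=0$.
\end{proof}

\begin{prop}\label{limit}
Let $\xi>0$ and let $Z$ be a $p$-sum with jumps at least $-\eta$. Suppose that $\EE Z\le-\eta\xi$ and that $Z$ is not identically zero. Then
$$\PP(Z<0)\ge\theta:=\min\{e^{-1/\kappa},\,1-e^{-\xi/\kappa}\}.$$
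If equality holds, then $\sigma=0$, $\EE Z=-\eta\xi$, and one of the following holds:
\begin{itemize}
\item[(i)] $\eta>0$, $\theta=1-e^{-\xi/\kappa}$, and $\Pi$ is a mass of at most $\xi$ at the point $-\eta$;
\item[(ii)] $\eta=0$ and $\Pi$ is a unit mass at a point $z>0$.
\end{itemize}
\end{prop}

\begin{proof}
The hypotheses give $G>0$, so $u>0$. Suppose that $u\le\theta$. Then $u<q$, $\vp(u)\ge u$ and $\ell(u)\le\xi$, while $G\ge O+\eta\xi$. By Lemma \ref{good},
$$O\ge\frac{\vp(u)}u\big(G-\eta\ell(u)\big)\ge G-\eta\ell(u)\ge G-\eta\xi\ge O.$$
So equality holds throughout, and in particular $\Lambda(Z)=0$ and $\EE Z=-\eta\xi$. If $\eta>0$, then $\ell(u)=\xi$, that is, $u=1-e^{-\xi/\kappa}$. If $\eta=0$, then $\vp(u)=u$, that is, $u=e^{-1/\kappa}$. In either case $u=\theta$, which proves the inequality.

Since $0<u<1/2$ and $\EE Z\le0$, the variable $Z$ is neither constant nor normal. Thus $\Pi\ne0$. We claim that $\Pi$-almost every $y$ satisfies (a) or (b). For $p>0$, write $Z=Z_0+y_iB_i$ and use Lemma \ref{step}.

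For $p=0$ we take $Z_0=Z$. If the claim is false, there is a bounded set $J$, bounded away from $0$ and with $\Pi(J)>0$, on which the derivative $D(y)$ from Lemma \ref{inf} is positive. Write $Z$ as the independent sum of a $0$-sum $Z^\eps$ and a compound Poisson variable with L\'evy measure $\eps\Pi|_J$. Let $\mathbf s(\cdot)$ denote the triple $(u,G,O)$. Then
$$\mathbf s(Z^\eps)=\mathbf s(Z)-\eps\int_J\big(\mathbf s(Z+y)-\mathbf s(Z)\big)\,d\Pi+O(\eps^2).$$
Hence $\Lambda(Z^\eps)=-\eps\int_JD\,d\Pi+o(\eps)<0$, contrary to Lemma \ref{good}. This proves the claim.

If $\eta>0$, all jumps equal $-\eta$ and $Z\le0$. So $\sigma=0$ and $Z=b-\eta M$, where $b\le0$ and $M$ counts the jumps. From $\EE Z=-\eta\xi$ we get $\EE M\le\xi$, which is (i).

If $\eta=0$, then (a) shows that $Z$ is bounded below and that every jump is at least $z=-\operatorname{ess\,inf}Z>0$. So $\sigma=0$, the measure $\Pi$ is finite, and $Z<0$ exactly when no jump occurs. This event has probability $e^{-\Pi(\mathbb R)/\kappa}$, so $\Pi$ has mass $1$. Finally, $\EE Z=0$ means that $\int y\,d\Pi=z$, which gives (ii).
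\end{proof}

\begin{proof}[Proof of Theorem \ref{signed}]
Apply Proposition \ref{limit} to $Z=S-\EE S-\xi$ with $\eta=1$, and note that $e^{-1/\kappa}=(1-p)^{1/p}$.
\end{proof}

\section{Allocations close to a cover or a clique}\label{local}

We begin with some estimates for sampling without replacement. Put $h(y)=\min(y^2,|y|)$.

\begin{lemma}\label{mom}
Let $y_1,\dots,y_N$ be real numbers, let $A$ be a uniformly random $j$-subset of $[N]$, and let $Z=\sum_{e\in A}y_e$. For $R>0$ put $V=V(R)=\frac jN\sum_eh(y_e/R)$.
\begin{itemize}
\item[(i)] $\EE|Z-\EE Z|\le R(\sqrt V+2V)$.
\item[(ii)] If $\sum y_e=0$, $j\le N/2$ and $V\le1$, then $\EE|Z|\ge\frac3{40}RV$.
\item[(iii)] If $\sum y_e=0$ and $0<V<1$, then $\PP\big(\sum_{e\in A}\min(y_e,R)\ge zR\big)\le eV^z$ for all $z>0$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $R=1$. For (i), bound the contribution of the terms with $|y_e|\le1$ by its standard deviation, and that of the other terms by the triangle inequality.

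For (ii), let $g_e$ be $y_e$ truncated to $[-1,1]$, let $U=\sum_{e\in A}g_e$, and let $\chi$ denote truncation to $[-5,5]$. Exchange a random $a\in A$ for a random $b\notin A$, obtaining new sums $Z'$ and $U'$. We have $\EE(Z-Z'\mid A)=\frac{N}{j(N-j)}Z$, so by exchangeability
$$\EE[Z\chi(U)]=\frac{j(N-j)}{2N}\,\EE\big[(y_b-y_a)(\chi(U')-\chi(U))\big].$$
The expression inside the last expectation is nonnegative. Note that $|\sum g_e|\le\sum h(y_e)$. Hence, given $a$ and $b$, the sum $U-g_a$ has mean at most $V+1\le2$ in absolute value and variance at most $V\le1$. So it lies in $[-4,4]$ with probability at least $3/4$, and then $\chi(U')-\chi(U)=g_b-g_a$. Since $\EE(y_b-y_a)(g_b-g_a)=\frac2{N-1}\sum h(y_e)$, we obtain $5\,\EE|Z|\ge\frac38V$.

For (iii), use $e^{t\min(y,1)}\le1+ty+e^th(y)$ for $t\ge0$. By Hoeffding's theorem \cite{H}, an exponential moment for sampling without replacement is at most the corresponding moment for sampling with replacement. So the probability in question is at most $\exp(e^tV-tz)$. Take $e^t=1/V$.
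\end{proof}

For the rest of this section $k,T\ge2$ and $n=kT+x$ with $x\ge1$. We call the weights \emph{normalized} if they have total $T$ and
$$1\ge w_1\ge\dots\ge w_{kT}\ge0=w_{kT+1}=\dots=w_n.$$
The failure probabilities of the cover and of the clique are
$$\alpha=\binom{n-T}k\Big/\binom nk\qquad\text{and}\qquad\beta=1-\binom{kT}k\Big/\binom nk.$$
Let $\tau$ be the probability that a random $k$-subset of $[n]\setminus[T]$ succeeds, and let
$$W=\frac1T\sum_{e\le kT}h(kw_e-1).$$
These two quantities measure the distance from the cover and from the clique, respectively.

\begin{lemma}\label{cover}
There is an absolute constant $\eps_1>0$ such that if the weights are normalized, $T/18\le x\le T$ and $\tau\le\eps_1$, then at least $\binom{n-T}k$ of the $k$-sets fail.
\end{lemma}

\begin{proof}
For $i\in[T]$, let $\phi_i$ be the probability that $i$ together with a random $(k-1)$-subset of $[n]\setminus[T]$ fails. The number of failing sets is at least
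$$(1-\tau)\binom{n-T}k+\binom{n-T}{k-1}\sum_i\phi_i.$$
Since $\binom{n-T}k\le T\binom{n-T}{k-1}$, it suffices to prove that $\frac1T\sum\phi_i\ge\tau$.

Let $\mu\le T/n<1/k$ be the average weight outside $[T]$, and put $y_e=w_e-\mu\ge-\mu$ for $e>T$. If all $y_e$ vanish, then $\tau=0$. Otherwise we use Lemma \ref{mom} for these numbers with $j=k-1\le(n-T)/2$, and choose $\rho$ with $V(\rho)=1$. Put $\xi=x/T$ and $t_i=1-w_i-(k-1)\mu$. Then
$$\phi_i=\PP(Z<t_i)\qquad\text{and}\qquad\sum_it_i=(n-T)\mu-T(k-1)\mu=T\xi\mu.$$
Let $t=t_T>0$ be the largest of the $t_i$.

We claim that $\PP(Z<\xi\mu-c_1\rho)\ge c_2$, where $c_1=3/160$ and $c_2>0$ is absolute. If $\rho<\mu/200$, then $\xi\mu-c_1\rho\ge10\rho$, and the claim follows from $\EE|Z|\le3\rho$. Suppose that $\rho\ge\mu/200$. By Lemma \ref{mom}(ii), $\EE(-Z)_+\ge2c_1\rho$. The sum $\sum_{e\in A}\min(y_e,\rho)$ is at most $Z$, has mean in $[-\rho,0]$, and has variance at most $\rho\max(\rho,\mu)$. Hence $\EE(-Z)_+^2\le201\rho^2$, and the claim follows from the Paley--Zygmund inequality.

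The numbers $t_i-\xi\mu+c_1\rho$ have average $c_1\rho$ and are at most $t+c_1\rho$. So a fraction at least $c_1\rho/(t+c_1\rho)$ of them are nonnegative. By the claim,
\begin{equation}\label{phi}
\frac1T\sum_i\phi_i\ge\frac{c_1c_2}2\min(1,\rho/t).
\end{equation}

Next we show that $\tau\le64(\rho/t)^2$. We may assume that $t>4\rho$. Put $R=t/2$. Since $RV(R)$ is nonincreasing in $R$, the quantity $V'=\frac k{k-1}V(R)$, which corresponds to samples of size $k$, is at most $4\rho/t<1$. A successful $k$-set $A\subseteq[n]\setminus[T]$ satisfies
$$\sum_{e\in A}y_e\ge t+(w_T-\mu),$$
and every $y_e$ is at most $w_T-\mu$. So either $A$ has two elements with $y_e>R$, or $\sum_{e\in A}\min(y_e,R)\ge2R$. These events have probabilities at most $V'^2/2$ and $eV'^2$, the latter by Lemma \ref{mom}(iii). This proves the bound on $\tau$.

It follows that $\tau\le8\sqrt\tau\min(1,\rho/t)$. For small $\tau$, this is at most the right side of \eqref{phi}.
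\end{proof}

\begin{lemma}\label{clique}
There is an absolute constant $\eps_2>0$ such that if the weights are normalized, $kT\ge50$, $\beta\le9/19$ and $W\le\eps_2$, then at most $\binom{kT}k$ of the $k$-sets succeed.
\end{lemma}

\begin{proof}
Let $\delta$ be the probability that a random $k$-subset of $[kT]$ fails, and let $\lambda$ be the probability that a random $(k-1)$-subset of $[kT]$ succeeds. Smaller random subsets succeed with probability at most $\lambda$. So the number of successful $k$-subsets of $[n]$ is at most
$$\binom{kT}k\Big(1-\delta+\frac{\beta}{1-\beta}\lambda\Big),$$
and it suffices to prove that $\delta\ge0.9\lambda$. If $W=0$, then $\lambda=0$, so assume $W>0$.

We use Lemma \ref{mom} for $y_e=kw_e-1\ge-1$, $e\le kT$, with $j=k$ and $R=1$. Then $V=W$ and $\delta=\PP(Z<0)$. By part (ii), $G=\EE(-Z)_+=\EE Z_+\ge3W/80$. By part (iii), applied to the numbers $-y_e$,
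$$G\le1.05\,\delta+\int_{1.05}^\infty eW^z\,dz\le1.05\,\delta+G/100,$$
provided $\eps_2$ is small. Thus $\delta\ge0.94\,G$.

Now draw the sample in order. Suppose that the first $k-1$ elements already have weight $1+z/k$ with $z\ge0$. Then the conditional mean of $Z$ is
$$z+\frac{kT-k-z}{kT-k+1}\ge\frac{kT-k}{kT-k+1}\ge0.96.$$
Hence $G\ge0.96\lambda$, and $\delta\ge0.9\lambda$ follows.
\end{proof}

\section{Optimal allocations for all large $n$}\label{proofmain}

In this section we prove Theorem \ref{main}. For bounded $k$ we rely on the following result.

\begin{theorem}[Chi, Sun and Wang {\cite[Theorem 1.2]{CSW}}]\label{csw}
Let $k\ge2$ and $0<b\le1/k$. If $X_1,\dots,X_k$ are independent, identically distributed and nonnegative, with mean at most $b$, then
$$\PP(X_1+\dots+X_k\ge1)\le\max\{1-(1-b)^k,(kb)^k\}.$$
Equality is possible only if their common law is $(1-b)\delta_0+b\delta_1$ or $(1-kb)\delta_0+kb\,\delta_{1/k}$.
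\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{lower}, only the upper bound is needed. The case $k=1$ is trivial. For $T=1$, the weights of all $k$-sets add up to at most $\binom{n-1}{k-1}$, which gives the result. For each fixed pair $(k,T)$ and large $n$, the result follows from the theorem of Erd\H{o}s \cite{E} quoted in the introduction, since $\nu\le\nu^*$. So it suffices to prove the bound for all $n=kT+x$, assuming that $k,T\ge2$ and that $kT$ is sufficiently large. The case $x=0$ is trivial.

\medskip\noindent\emph{Reduction to the transition.} We first normalize the weights, by the linear substitution used in \cite{AFHRRS}. Sort them in decreasing order and put $c=w_{kT+1}<1/k$. Replace each $w_e$ by $(w_e-c)_+/(1-kc)$. Successful $k$-sets remain successful, and the total is at most $(T-(kT+1)c)/(1-kc)\le T$. Then truncate the weights at $1$, and increase the first $kT$ of them, keeping them at most $1$, until the total is $T$.

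Clearly $F^T(k,n)$ is nondecreasing in $n$. Also, if the cover is optimal for some $n\ge kT$, then it is optimal for $n+1$. Indeed, normalized weights on $[n+1]$ have $w_{n+1}=0$, and at least $\binom{n-T}k$ of the $k$-subsets of $[n]$ fail. By the Kruskal--Katona theorem, these contain at least $\binom{n-T}{k-1}$ sets of size $k-1$. Each of them still fails when $n+1$ is added.

Let $x_1\ge1$ be the least $x$ for which $\alpha\le\beta$. By the preceding paragraph it suffices to treat $x=x_1$ and, if $x_1\ge2$, also $x=x_1-1$. Since $\binom{(k+1)T}k\ge2\binom{kT}k$, we have $x_1\le T$. For $x\le T$,
\begin{equation}\label{alpha}
\frac19\le\Big(\frac{k-1}{k+1}\Big)^k\le\Big(1-\frac T{kT-k+1}\Big)^k\le\alpha\le\Big(\frac k{k+1}\Big)^k\le\frac49 .
\end{equation}
As $\beta\le kx/n\le x/T$, we get $x_1\ge T/9$. So we may assume that $T/18\le x\le T$.

Suppose that there is a sequence of normalized counterexamples in this range with $kT\to\infty$. In each of them a random $k$-set fails with probability less than $\min(\alpha,\beta)$. We will show that, along a subsequence,
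\begin{equation}\label{dich}
\text{either}\quad\tau\to0,\qquad\text{or}\quad W\to0\ \text{ and }\ \beta\le\alpha+o(1).
\end{equation}
In view of \eqref{alpha}, this contradicts Lemma \ref{cover} or Lemma \ref{clique}. We pass to subsequences freely.

\medskip\noindent\emph{Case 1: $k$ is fixed.} Then $T\to\infty$. We may assume that $T/n\to b\in(0,1/k)$ and that the weight of a random node converges in distribution to a law on $[0,1]$ with mean $b$. We have $\alpha\to(1-b)^k$ and $\beta\to1-(kb)^k$. Sampling with and without replacement differ by $o(1)$ in total variation, and success is a closed condition. So the limit law attains equality in Theorem \ref{csw}.

If it is the first law there, then all but $o(n)$ of the weights outside $[T]$ are $o(1)$, so $\tau\to0$. If it is the second, then all but $o(n)$ of the first $kT$ weights are $1/k+o(1)$, so $W\to0$. In this case the maximum in Theorem \ref{csw} equals $(kb)^k$, so $\beta\le\alpha+o(1)$.

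\medskip\noindent\emph{Case 2: $k\to\infty$.} We may assume that $1/T\to p\in[0,1/2]$ and $x/T\to\xi>0$. Put $p_n=k/n$, so that $p_nT\to1$ and $p_nx\to\xi$. With $\kappa$ as in Section \ref{prob},
$$\alpha=\prod_{i<T}\Big(1-\frac k{n-i}\Big)\to e^{-1/\kappa},\qquad 1-\beta=\prod_{i<x}\Big(1-\frac k{n-i}\Big)\to e^{-\xi/\kappa}.$$
Let $\mu=kT/n$ and $y_e=kw_e-\mu$. Then $y_e\ge-1$ and $\sum y_e=0$, and a $k$-set $A$ fails exactly when $\sum_{e\in A}y_e<p_nx$. Let $R$ be the least number in $[1,\infty)$ for which $V(R)=p_n\sum h(y_e/R)\le1$. We may assume that $1/R\to\eta\in[0,1]$.

We pass to independent sampling by the coupling of H\'ajek \cite{Haj}. Order the nodes at random and let $K$ be an independent binomial variable with parameters $n,p_n$. The first $k$ nodes form a uniform $k$-set. The first $K$ nodes form a set containing each node independently with probability $p_n$. The two sets differ by a uniformly random set of size $|K-k|$, and $\EE|K-k|\le\sqrt k$. By Lemma \ref{mom}(i), their sums of $y_e/R$ differ by $o(1)$ in expectation. So $\sum_{e\in A}y_e/R$ has the same limits in distribution as $\sum_e(y_e/R)(B_e-p_n)$, where the $B_e$ are independent Bernoulli variables with parameter $p_n$.

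The measures $H_n=p_n\sum_eh(y_e/R)\,\delta_{y_e/R}$ have mass at most $1$ on the compact interval $[-1,\infty]$. So we may assume that they converge weakly to a measure $H$ on $[-\eta,\infty]$. The Bernoulli sums then converge in distribution to the $p$-sum with
$$\sigma^2=(1-p)H(\{0\}),\qquad d\Pi=dH/h\ \text{ on }\mathbb R\setminus\{0\},\qquad\text{mean }-H(\{\infty\}).$$
For $p>0$, this holds because only boundedly many coefficients exceed any fixed positive size, and the central limit theorem applies to the rest. For $p=0$, the logarithm of the characteristic function is $\int(e^{isy}-1-isy)h(y)^{-1}dH_n+o(1)$, and the integrand extends continuously to $0$ and $\infty$.

Thus $(\sum_{e\in A}y_e-p_nx)/R$ converges to a $p$-sum $Z$ with jumps at least $-\eta$ and with $\EE Z=-\eta\xi-H(\{\infty\})$. This $Z$ is not identically zero. That is clear if $\eta>0$, while if $\eta=0$, then eventually $V(R)=1$, so $H$ has mass $1$. Since $\{Z<0\}$ is an open condition,
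$$\PP(Z<0)\le\lim\min(\alpha,\beta)=\theta.$$
Hence equality holds in Proposition \ref{limit}. In particular, $H$ has no mass at $0$ or at $\infty$.

Suppose that alternative (i) of that proposition holds. Then $\beta\le\alpha+o(1)$, the scale $R$ is bounded, and $\lim V(R)\le\xi h(\eta)$. The $x$ nodes outside $[kT]$ alone contribute $p_nx\,h(\mu/R)\to\xi h(\eta)$ to $V(R)$. Therefore $p_n\sum_{e\le kT}h(y_e)\to0$. Since $0\le1-\mu\le1/k$ and $h(a+b)\le4h(a)+4h(b)$, it follows that $W\to0$.

Suppose that alternative (ii) holds, and call a node \emph{heavy} if $y_e/R>z/2$. The number of heavy nodes is $(1+o(1))/p_n=(1+o(1))T$. So a random $k$-set contains a heavy node outside $[T]$ with probability $o(1)$. The other nodes contribute $o(1)$ to $V(R)$, and their contribution to $\sum_{e\in A}y_e/R$ has mean $-z+o(1)$. By Lemma \ref{mom}(i), it tends to $-z$ in probability. Hence a random $k$-set succeeds and avoids $[T]$ with probability $o(1)$. As $\alpha\ge1/9$, we get $\tau\to0$.

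This establishes \eqref{dich} and completes the proof.
\end{proof}

\section{An application to the binomial model}\label{appl}

\begin{proof}[Proof of Corollary \ref{binom}]
The cover attains the stated probability. For the upper bound we may assume by continuity that $0<p<1/T$. Let $Z=\sum w_eB_e-1$, where $B_e$ indicates that node $e$ is read, and take $\eta=0$. We must show that $u\ge q^T$.

We have $G-O=-\EE Z\ge1-pT>0$, so $u>0$. Also $G\le u$, because $Z\ge-1$. If $u\ge q$, we are done. Otherwise Lemma \ref{good} gives
$$u(1-pT)\le u(G-O)\le\big(u-\vp(u)\big)G=(1+\kappa\ln u)\,G.$$
The left side is positive and $G\le u$, so $1-pT\le1+\kappa\ln u$. This is the required inequality.
\end{proof}

\section{Concluding Remarks}

\begin{itemize}
\item We have found an optimal storage allocation for every integer budget and every sample size, once the number of nodes exceeds an absolute constant. The compactness argument gives no explicit value of this constant. We expect Theorem \ref{main} to hold for all $n$. A version of Lemma \ref{step} for sampling without replacement would be a natural route to this.

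\item Integrality of $T$ is essential in our proof, because the term $(1-p)^{1/p}$ in Theorem \ref{signed} matches the cover only when $1/p$ is an integer. For the fractional Erd\H{o}s conjecture with $\nu^*(H)<s$ and $s$ fixed, one would need to replace $(1-1/s)^s$ by $(1-1/s)^{s-1}$ for sums with $p=1/s$ and positive coefficients. This is a special case of a conjecture of Cs\'oka \cite{Cs}, and Lemma \ref{step} does not give it.

\item The main open problem remains the conjecture of Erd\H{o}s for integer matchings. For a fixed matching number $T$ and large $k$, its difficult range is $n$ close to $k(T+1)$. There even its fractional form needs the improvement described in the previous remark.
\end{itemize}

\end{document}
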